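\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\def\H{{\mathbb{H}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\cW{{\mathcal{W}}}
\def\cG{{\mathcal{G}}}
\def\cI{{\mathcal{I}}}
\def\cO{{\mathcal{O}}}
\def\cD{{\mathcal{D}}}
\def\tW{{\widetilde{W}}}
\def\tY{{\widetilde{Y}}}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand\vol{\operatorname{vol}}
\newcommand\area{\operatorname{area}}
\newcommand\Haar{\operatorname{Haar}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\SO{\operatorname{SO}}
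\newcommand\dev{\operatorname{dev}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\tr{\operatorname{tr}}

\begin{document}
\title{Geometrization of sofic approximations\\ in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Outside a set of small relative volume, every sofic approximation to $\Isom(\H^3)$ is almost isometric to a union of quotients by lattices. The small distortion cannot be removed, whereas for $\PSL(2,\R)$ no distortion is needed. This answers the questions of Bowen and Burton on the flexible stability of $\PSL(2,\R)$ and $\SO(3,1)$. The main step shows that a compact hyperbolic $3$-manifold with small boundary is close to a complete orbifold of finite volume, whatever its holonomy.
\end{abstract}

\noindent
{\bf Keywords}: sofic groups, flexible stability, hyperbolic $3$-manifolds, barycenter method\\
{\bf MSC}: 22E40, 57K32, 37A15

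\tableofcontents

\section{Introduction}

A {\bf sofic approximation} to a locally compact group $G$ is a space $M$ of finite volume with a partial action of $G$ which, around most points and up to a large scale, looks like $G$ acting on itself. The basic examples are the quotients $\Gamma\backslash G$ by lattices of large injectivity radius. The group is {\bf flexibly stable} if these are essentially the only examples, that is, if every good sofic approximation becomes a union of such quotients after a change on a small proportion of its volume.

These notions are due to Bowen and Burton, who asked whether $\PSL(2,\R)$ and $\SO(3,1)$ are flexibly stable \cite[Problem 13]{BB}. For discrete groups, flexible stability was proposed by Becker and Lubotzky \cite{BL} and proved for surface groups by Lazarovich, Levit and Minsky \cite{LLM}. Approximation by finite objects can no longer be taken for granted: there are non-sofic groups \cite{OAI}, and Gelander has shown that every rank one simple Lie group with finite center has invariant random subgroups that are not limits of lattices \cite{Gel}.

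For $G=\Isom(\H^3)$, a sofic approximation is in essence an incomplete hyperbolic $3$-manifold in which most points are far from the frontier. Nothing is known about the frontier. The holonomy may be dense, the developing map need not be injective, and the manifold may be reducible or toroidal. We show that such a manifold nevertheless determines lattices whose quotients almost coincide with it. In outline, we prove the following.
\begin{itemize}
\item Theorem \ref{T:main}. A compact hyperbolic $3$-manifold whose boundary is small compared with its volume is locally $(1+\delta)$-bi-Lipschitz to a complete hyperbolic orbifold, by a diffeomorphism between subsets that omit at most a proportion $\delta$ of each volume.
\item Theorem \ref{T:almost}. The group $\Isom(\H^3)$ is flexibly stable up to an arbitrarily small distortion.
\item Corollary \ref{C:mirror}. For $\PSL(2,\C)$, the same conclusion holds for the union of a sofic approximation and its mirror image.
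\item Corollary \ref{C:BS}. Every Benjamini--Schramm limit of compact hyperbolic $3$-manifolds with negligible boundary is a limit of complete orbifolds of finite volume.
\item Theorem \ref{T:space}. The distortion is necessary: $\SO(3,1)$, $\PSL(2,\C)$ and $\Isom(\H^3)$ are not flexibly stable.
\item Theorem \ref{T:plane}. The group $\PSL(2,\R)$ is flexibly stable.
\end{itemize}
We do not know whether the mirror image in Corollary \ref{C:mirror} can be dispensed with.

The lattices in Theorem \ref{T:main} are produced by geometrization. We put mirrors on the triangles and on the vertices of the boundary. The holonomy extends to the resulting orbifold, because reflection in a point commutes with reflection in every plane through that point. Hence the hyperbolic pieces of the orbifold have almost as much volume as the original manifold. A local barycenter construction maps the manifold onto these pieces with Jacobian at most $1+o(1)$ away from the boundary. The two estimates together force this map to be close to an isometry.

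The pattern of mirrors is the rectification of the boundary. For convex polyhedra, Belletti proved that the rectification maximizes volume \cite{Bel}. The Jacobian inequality is that of Besson, Courtois and Gallot \cite{BCG}, and Pieroni has used barycenters in trees of spaces to treat reducible $3$-manifolds \cite{Pie}. The closest stability results known to us are those of Song \cite{Song}, on metrics of almost minimal entropy on a fixed closed hyperbolic manifold, and of Brock and Bromberg \cite{BBr}, on the decay of a given deformation inside a convex core. In both, the manifold to compare with is given in advance. Here it has to be found, and the estimates must be uniform over all topological types. In dimension two we follow the idea from \cite{LLM} of cutting along a short graph with convex complement.

In \S 2 we turn sofic approximations into triangulated hyperbolic manifolds. Exact stability is decided in \S 3. The main theorem and its consequences are proved in \S 4, which does not depend on \S 3. Some questions are collected in \S 5.

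\section{Local $G$-spaces and hyperbolic manifolds}

\subsection{Definitions}

We use the terminology of \cite{BB}. A {\bf local $G$-space} is a space $M$ with a partial right action $(p,g)\mapsto p.g$ that is locally modeled on $G$. Haar measure induces a measure $\vol$ on $M$. For a pre-compact open $U\subset G$, let $M[U]$ be the set of $p$ such that $g\mapsto p.g$ is a homeomorphism from $U$ onto an open set and $p.g.h=p.gh$ whenever $g,h,gh\in U$. Then $M$ is a {\bf $(U,\eps)$-sofic approximation} if $\vol(M)<\infty$ and $\vol(M[U])\ge(1-\eps)\vol(M)$.

\begin{defn}\label{D:stable}
The group $G$ is {\bf flexibly stable} if for every $\delta>0$ and compact $C\subset G$ there are $U$ and $\eps$ with the following property. For every $(U,\eps)$-sofic approximation $M$ there are lattices $\Gamma_1,\dots,\Gamma_k$, open sets $M'\subset M$ and $X'\subset X=\bigsqcup_i\Gamma_i\backslash G$, and a homeomorphism $\Phi:M'\to X'$ such that
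\begin{enumerate}
\item $\vol(M')\ge(1-\delta)\vol(M)$ and $\vol(X')\ge(1-\delta)\vol(X)$;
\item $\Phi(p.g)=\Phi(p)g$ whenever $g\in C$ and $p,\,p.g\in M'$.
\end{enumerate}
The group is {\bf almost flexibly stable} if the same holds for every $\delta$, $C$ and every neighborhood $\cO$ of $1_G$, with (2) replaced by
\begin{enumerate}
\item[$2'$.] $\Phi(p.g)\in\Phi(p)g\cO$ whenever $g\in C$ and $p,\,p.g\in M'$, and $\Phi$ multiplies the volume of every Borel set by a factor in $[1-\delta,1+\delta]$.
\end{enumerate}
\end{defn}

\begin{remark}
The set $C$ does not appear in \cite{BB}. We include it because being a $(U,\eps)$-sofic approximation says nothing about the action of elements far outside $U$. Its presence only strengthens Theorem \ref{T:space}.
\end{remark}

\subsection{Frame bundles}

Let $G$ be $\PSL(2,\R)$, $\PSL(2,\C)$ or $\Isom(\H^3)$, acting on $\H^m$. Fix $o\in\H^m$ with stabilizer $K$, and put $U_r=\{g:d(o,go)<r\}$. Identify $G$ with the bundle of orthonormal frames of $\H^m$, taking only positive frames when $G$ is connected. Normalize Haar measure to project to hyperbolic volume.

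Hyperbolic manifolds are not assumed to be complete or connected. Let $p$ be a frame at a point $x$ of such a manifold $Z$, and suppose $\exp_x$ is defined on the ball of radius $r$. There is a unique local isometry $B(o,r)\to Z$ taking the frame $1_G$ to $p$. For $g\in U_r$ we write $p.g$ for the image of the frame $g$. Let $Z_r$ be the set of $x$ for which this local isometry exists and is injective. If $x\in Z_r$ and $d(x,y)\le s<r$, then $y\in Z_{r-s}$.

\begin{lem}\label{L:frames}
Let $R>1$ and let $M$ be a $(U_{2R},\eps)$-sofic approximation. There are open sets $M_1\subset M_0\subset M$ containing $M[U_{2R}]$ such that $M_0$ is the frame bundle of a hyperbolic manifold $Z$ with $\vol(Z\setminus Z_R)\le\eps\vol(Z)$. The two meanings of $p.g$ agree for $p\in M_1$ and $g\in U_{R-1}$.
\end{lem}

\begin{proof}
Let $M_0$ and $M_1$ be the unions of the sets $p.U_R$ and $p.U_1$, respectively, over $p\in M[U_{2R}]$. For such $p$ and for $g,h\in U_R$ we have $p.g.h=p.gh$. So $K$ acts freely on $M_0$. Put $Z=M_0/K$.

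Each $p\in M[U_{2R}]$ gives a chart $B(o,R)=U_R/K\to Z$. If $p.g=p'.g'$ with $g,g'\in U_R$, then $p.gh=p'.g'h$ for all $h\in U_R$. Thus the transition map is locally the isometry $g'g^{-1}$. It follows that $Z$ is hyperbolic with frame bundle $M_0$, and that $M[U_{2R}]$ projects into $Z_R$. The last statement can be read off in the charts.
\end{proof}

\subsection{Triangulations}

Throughout, $O(\cdot)$ hides only absolute constants.

\begin{lem}\label{L:triangulate}
Let $m\in\{2,3\}$ and $R\ge 1000$. Let $Z$ be a hyperbolic $m$-manifold of volume $V<\infty$ with $\vol(Z\setminus Z_R)\le\eps V$. There is a compact submanifold $W$ with $Z_R\subset W\subset Z_{R/3}$, triangulated by geodesic simplices of diameter at most $3$, such that $O(\eps V)$ simplices come within distance $R/8$ of $\partial W$.
\end{lem}

\begin{proof}
Take a maximal $1$-separated subset of $Z_{R/8}$ and perturb it slightly into general position. Its Delaunay cells triangulate a neighborhood of $Z_{R/4}$, with bounded valence and with diameters at most $3$. Let $W$ be the union of the closed stars, in the barycentric subdivision, of the vertices that lie in $Z_{R/2}$. This is a regular neighborhood of a finite complex, hence a compact manifold.

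No point within distance $R/8+10$ of $\partial W$ lies in $Z_R$. The balls of radius $1/3$ about the vertices are disjoint, so there are $O(\eps V)$ vertices within distance $R/8+6$ of $\partial W$. Bounded valence gives the count of simplices.
\end{proof}

\section{Exact stability}

\subsection{The hyperbolic plane}

\begin{thm}\label{T:plane}
The group $\PSL(2,\R)$ is flexibly stable.
\end{thm}

\begin{proof}
Let $C\subset U_{r_0}$. Choose $r$ large, then $R\ge 100r$ and $\eps=e^{-r/2}$. Let $Z$, $V$ and $W$ be given by Lemmas \ref{L:frames} and \ref{L:triangulate}. Let $P$ be a maximal $r$-separated subset of $Z_{R/4}$, so that $|P|=O(e^{-r/2}V)$.

Let $x$ be a vertex of $\partial W$ or a point of $P\cap W$. Choose four directions at $x$ at successive right angles. For each of them, the ball of radius $r$ centered at distance $r+1$ from $x$ in that direction contains a point of $P$. Join $x$ to this point by a geodesic segment. The segment has length at most $2r+1$. It makes an angle $\theta<\pi/8$ with the chosen direction, because $\sin\theta\le\sinh r/\sinh(r+1)\le e^{-1}$. So the four segments leave no gap of angle $\pi$ or more at $x$.

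Cut $W$ along all of these segments. The pieces are compact surfaces with piecewise geodesic boundary of total length
$$\ell=O(re^{-r/2}V).$$
All their angles are at most $\pi$. At the points $x$ this holds by construction, and every other corner lies in the interior of a segment or of an edge of $\partial W$.

Thus each piece $Q$ is a convex subset of a complete surface without cusps, and it contains the convex core $Q_0$ of that surface. Let $t$ be the distance to $Q_0$. Outside $Q_0$ the vector field $\tanh(t)\nabla t$ has divergence $1$ and norm at most $1$. Hence $\area(Q\setminus Q_0)$ is at most the length of $\partial Q$. If $Q$ is a disk, then $Q_0$ is empty and the same bound follows by using $\tanh(t/2)\nabla t$, where $t$ is the distance to a point. Nearest point projection shows that $\partial Q_0$ is no longer than $\partial Q$.

Keep only the two-dimensional cores. Their boundary curves are closed geodesics of $Z$ contained in $Z_{R/3}$. Each has length at least $1$, so there are at most $\ell$ of them. Along each one attach a one-holed torus, which has area $2\pi$. The result is a closed oriented hyperbolic surface $N$, possibly disconnected, with $\area(N)\le V+2\pi\ell$.

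Let $M'$ consist of the frames in $M_1$ based at points of the cores at distance more than $r_0$ from the core boundaries. The inclusion of the cores in $N$ defines $\Phi$, and (2) holds. The part of $M$ that has been discarded has volume at most $2\eps\vol(M)+\ell(1+\sinh r_0)$. So (1) holds when $r$ is large.
\end{proof}

\subsection{Hyperbolic space}

\begin{thm}\label{T:space}
None of $\SO(3,1)$, $\PSL(2,\C)$ and $\Isom(\H^3)$ is flexibly stable.
\end{thm}

Each of these groups $G$ has identity component $\PSL(2,\C)$ and acts properly and transitively on $\H^3$, so $U_r$ is defined as before. The obstruction is that $\tr^2\gamma$ is algebraic for every element $\gamma$ of a lattice in $\PSL(2,\C)$ \cite[Theorem 3.1.2]{MR}.

\begin{lem}\label{L:transcendental}
For all $R,\eps>0$ there are a torsion-free discrete group $\Lambda<\PSL(2,\C)$ and an open set $M\subset\Lambda\backslash G$ such that $M$ is a $(U_R,\eps)$-sofic approximation and $\tr^2\lambda$ is transcendental for every $\lambda\in\Lambda\setminus\{1\}$.
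\end{lem}

\begin{proof}
Take a closed fibered hyperbolic $3$-manifold. After passing to a finite cover, its injectivity radius exceeds $R+1$. Its infinite cyclic cover contains a relatively compact open set $D$ in which all but a proportion $\eps/2$ of the points are at distance more than $R+1$ from $\partial D$.

By Thurston's work, the cyclic cover is a strong limit of quasi-Fuchsian manifolds \cite[Chapter 3]{McM}. So $D$ embeds with bi-Lipschitz constant as close to $1$ as we like in every manifold from some non-empty open subset of quasi-Fuchsian space. For each non-trivial element of the surface group, $\tr^2$ is a non-constant holomorphic function on this connected space. By Baire's theorem we can choose a group $\Lambda$ in the open subset for which all these values are transcendental. Let $M$ be the preimage in $\Lambda\backslash G$ of the copy of $D$, with the restricted action.
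\end{proof}

\begin{proof}[Proof of Theorem \ref{T:space}]
The group $G$ is non-amenable and generated by $U_1$. So there is $c>0$ such that every Borel set $S\subset G$ of finite measure satisfies $\Haar(Sg\setminus S)\ge c\Haar(S)$ for some $g\in U_1$. Fix $\delta$ with $2\delta<c(1-\delta)$, and let $C=\overline{U_1}$. Suppose $G$ is flexibly stable. Take $M$ from Lemma \ref{L:transcendental} with $R$ large and $\eps<\delta$ small, and let $\Phi:M'\to X'$ be as in Definition \ref{D:stable}.

Let $\widetilde M'\subset G$ be the preimage of $M'$. Consider the equivalence relation on $\widetilde M'$ generated by $a\sim ag$, where $g\in U_1$ and $a,ag\in\widetilde M'$. Its classes are open and are permuted by $\Lambda$. If $a\sim\lambda a$, then repeated use of (2) shows that $a^{-1}\lambda a$ fixes $\Phi(\Lambda a)$. Then $\lambda$ is conjugate in $G$ to an element of a lattice of $\PSL(2,\C)$, so $\tr^2\lambda$ is algebraic and $\lambda=1$.

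Thus $\Lambda$ permutes the classes freely. Let $S$ be the union of one class from each orbit. It projects bijectively to $M'$, and $Sg\cap\widetilde M'\subset S$ for $g\in U_1$. Therefore
$$\Haar(Sg\setminus S)=\vol(M'g\setminus M')\le(\eps+\delta)\vol(M)<c\Haar(S)$$
for all $g\in U_1$, which is a contradiction.
\end{proof}

\section{Almost stability in dimension three}

\subsection{The geometric theorem}

From now on $G=\Isom(\H^3)$. A local diffeomorphism $\phi$ of hyperbolic manifolds induces a map of frame bundles, which sends $p$ to the orthogonal part of $d\phi\circ p$ in the polar decomposition. Most of this section is devoted to the following statement.

\begin{thm}\label{T:main}
For all $\delta,r>0$ and every neighborhood $\cO$ of $1_G$ there are $R,\eps>0$ such that the following holds. Let $W$ be a compact hyperbolic $3$-manifold with boundary, triangulated by geodesic simplices of diameter at most $10$. Suppose that at most $\eps\vol(W)$ simplices come within distance $R$ of $\partial W$. Then there are a complete hyperbolic $3$-orbifold $N$ of finite volume with finitely many components, open sets $W'\subset W$ and $N'\subset N$, and a diffeomorphism $\phi:W'\to N'$ such that
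\begin{enumerate}
\item $\vol(W')\ge(1-\delta)\vol(W)$ and $\vol(N')\ge(1-\delta)\vol(N)$;
\item $d\phi$ and its inverse have norm at most $1+\delta$;
\item the induced map $\Phi$ of frames satisfies $\Phi(p.g)\in\Phi(p)g\cO$ whenever $g\in U_r$ and $p$ and $p.g$ lie over $W'$.
\end{enumerate}
\end{thm}

Write $V=\vol(W)$, and let $n$ be the number of simplices within distance $R$ of $\partial W$. We may work along a sequence with $R\to\infty$ and $n/V\to0$. The symbol $o(1)$ denotes a quantity that tends to zero along the sequence, uniformly in all points involved. A point is {\bf deep} if its distance to $\partial W$ exceeds $R$. The points that are not deep have volume $O(n)$.

The constructions below are made for each component of $W$, and the volume estimates are then added up. So we describe them for connected $W$. Let $\tW$ be the universal cover and $\dev:\tW\to\H^3$ the developing map. Let $T$ be the second barycentric subdivision of the given triangulation, again with geodesic simplices.

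\subsection{A reflection orbifold}

For a simplex $\sigma$ of the original triangulation of $\partial\tW$, let $E_\sigma$ be the closed star of its barycenter in the second barycentric subdivision of $\partial\tW$. These disks tile $\partial\tW$, and two of them meet exactly when one simplex is a face of the other. We put mirrors on the disks of the vertices and of the triangles, but not on those of the edges.

Let $\cW$ be the right-angled Coxeter group with a generator $s_v$ for each vertex and $s_t$ for each triangle of $\partial\tW$, where $s_v$ and $s_t$ commute if $v\in t$. Put
$$\tY=(\cW\times\tW)/\sim,\qquad \Pi=\cW\rtimes\pi_1(W),$$
where $(ws_\sigma,x)\sim(w,x)$ for $x\in E_\sigma$. This is the basic construction of \cite[Chapters 5 and 9]{Dav}. The space $\tY$ is a simply connected $3$-manifold, tiled by copies of $\tW$ called {\bf chambers}. The group $\Pi$ acts properly on it with quotient $W$.

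The boundary of $\tY$ consists of the copies of the disks $E_e$, where $e$ is an edge. Such a disk is a square bounded by the mirrors of the endpoints $v,v'$ of $e$ and of the two triangles $t,t'$ containing $e$. So each boundary component is a plane tiled by squares, with stabilizer conjugate to $\langle s_v,s_{v'}\rangle\times\langle s_t,s_{t'}\rangle$.

Let $\Pi_0$ be the kernel of the homomorphism $\Pi\to(\Z/2)^3$ that records the parity of the number of letters $s_v$, the parity of the number of letters $s_t$, and the orientation character of $\pi_1(W)$. Put $d=[\Pi:\Pi_0]$. The group $\Pi_0$ acts freely and preserves orientation. Hence $Y=\Pi_0\backslash\tY$ is a compact orientable $3$-manifold whose boundary is a union of tori. The finite group $\Pi/\Pi_0$ acts on $Y$, smoothly for a suitable smooth structure.

Let $v_3$ be the volume of the regular ideal tetrahedron, and let $\|Y,\partial Y\|$ be the simplicial volume.

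\begin{lem}\label{L:lower}
We have $v_3\|Y,\partial Y\|\ge d\,(V-O(n))$.
\end{lem}

\begin{proof}
Define $\rho:\Pi\to G$ as follows. On $\pi_1(W)$ it is the holonomy. The element $\rho(s_t)$ is the reflection in the plane containing $\dev(t)$, and $\rho(s_v)$ is the reflection in the point $\dev(v)$. If $v\in t$, these two involutions commute. The assignment is compatible with the action of $\pi_1(W)$, so $\rho$ is a homomorphism.

Both kinds of reflection reverse the orientation of $\H^3$. Thus $\rho(\gamma)$ preserves the orientation of $\H^3$ if and only if $\gamma$ preserves that of $\tY$. In the notation above, $\rho(s_vs_{v'})$ is a translation along the line containing $\dev(e)$, and $\rho(s_ts_{t'})$ is a rotation about it. So the stabilizer in $\Pi_0$ of each boundary plane fixes a point at infinity.

Choose a $\Pi_0$-equivariant map $q:\tY\to\overline{\H^3}$ which is constant on each boundary plane and satisfies $q(w,x)=\rho(w)\dev(x)$ for $x$ in the interior of $\tW$. It need not be continuous. To a singular $3$-simplex of $Y$ assign the signed volume of the geodesic tetrahedron spanned by the $q$-images of the vertices of a lift. This is a cocycle, it is bounded by $v_3$, and it vanishes on $\partial Y$. So its value on the fundamental class is at most $v_3\|Y,\partial Y\|$.

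We compute this value from the triangulation of $Y$ by $d$ copies of $T$. A tetrahedron of $T$ disjoint from $\partial W$ contributes its own volume in each copy, always with the same sign, which we take to be positive. The other tetrahedra number $O(n)$, and each has volume and contribution at most $v_3$ in absolute value.
\end{proof}

\subsection{The lattices}

We decompose $Y$ equivariantly. By the equivariant sphere theorem \cite{MY,Dun} and the Poincar\'e conjecture, there is a $\Pi/\Pi_0$-invariant finite family of disjoint spheres such that cutting along them and capping with balls gives irreducible manifolds. The action extends over the caps by coning. In every irreducible summand that has a hyperbolic JSJ piece, the JSJ tori can be chosen invariant \cite{MS}. We replace each torus by the boundary of a thin invariant collar and shrink the caps, so that the tori miss the caps.

Let $\Sigma\subset Y$ be the union of these spheres and tori. By geometrization \cite{Per} and the theorems of Gromov, Thurston and Soma \cite{Gro,Thu,Som},
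\begin{equation}\label{E:soma}
v_3\|Y,\partial Y\|=\text{the total volume of the hyperbolic pieces of $Y$}.
\end{equation}

A {\bf region} is a component of the preimage of $Y\setminus\Sigma$ in $\tY$. Because $\tY$ is simply connected, the regions are the vertices of a tree. Let $\Om$ be a {\bf hyperbolic region}, meaning one that lies over a hyperbolic piece. Its stabilizer in $\Pi_0$ is the fundamental group of that piece, and acts as a lattice on a copy $H_\Om$ of $\H^3$. This group is normal and of finite index in the stabilizer of $\Om$ in $\Pi$. By Mostow--Prasad rigidity, the action extends to an isometric action of the whole stabilizer, whose image is a lattice $\Lambda_\Om$. We choose the spaces $H_\Om$ so that $\Pi$ acts on their disjoint union, and define
$$N=\Pi\backslash\bigsqcup_\Om H_\Om.$$
This is a finite union of orbifolds $\Lambda_\Om\backslash H_\Om$. The hyperbolic pieces of $Y$ cover it with degree at most $d$. So Lemma \ref{L:lower} and (\ref{E:soma}) give
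\begin{equation}\label{E:lower}
\vol(N)\ge V-O(n).
\end{equation}

Next we define Borel maps $\pi_\Om:\tY\to\overline{H_\Om}$ satisfying $\pi_{\gamma\Om}(\gamma y)=\gamma\pi_\Om(y)$ for all $\gamma\in\Pi$.
\begin{itemize}
\item Each component of $\tY\setminus\Om$ is attached to $\Om$ along a plane or a sphere, and $\pi_\Om$ is constant on it. For a plane, the value is the parabolic point fixed by the corresponding torus group. For a sphere, the value is a point of $H_\Om$ fixed by the finite group that stabilizes both $\Om$ and the sphere.
\item On a component of $\partial\tY$ contained in $\Om$, the value is the corresponding parabolic point.
\item If $\sigma$ is an open simplex of the lift of $T$ not contained in $\partial\tY$, then $\pi_\Om$ is constant on $\sigma\cap\Om$. The value is a point of $H_\Om$ fixed by the finite group that stabilizes both $\Om$ and $\sigma$.
\end{itemize}
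The choices are made once for each $\Pi$-orbit. Then $\pi_\Om$ takes finitely many values on each compact set, and its values form finitely many $\Lambda_\Om$-orbits. The tree structure gives the following.
\begin{quote}
$(*)$\quad If $\Om\ne\Om'$, then $\tY$ is the union of a set on which $\pi_\Om$ is constant and a set on which $\pi_{\Om'}$ is constant.
\end{quote}
Indeed, take the component of $\tY\setminus\Om$ containing $\Om'$ and the component of $\tY\setminus\Om'$ containing $\Om$.

\subsection{The median map}

We attach a probability measure $\mu_x$ on $\tY$ to each point $x$. Put $L=R/4$. Fix a smooth function $\eta$ that is positive on $(1,2)$ and zero elsewhere.

Suppose $x\in\tW$ is at distance more than $3L$ from $\partial\tW$. The exponential map identifies a ball of radius $3L$ in $\H^3$ with a subset of $\tW$, and it is injective because $\dev$ is a left inverse. Let $\nu_x$ be the probability measure on this ball whose density at hyperbolic distance $t$ from $x$ is proportional to
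$$e^{-2t}\eta(t/L)^2 .$$

For any $x\in\tW$, let $\lambda_x$ be the probability measure on the vertices of the lift of $T$ given by the barycentric coordinates of $x$. These coordinates are defined using the hyperboloid model. Choose a $1$-Lipschitz function $\alpha:W\to[0,\pi/2]$ which vanishes within distance $3L+1$ of $\partial W$ and equals $\pi/2$ at deep points. Put
$$\mu_x=\cos^2\alpha(x)\,\lambda_x+\sin^2\alpha(x)\,\nu_x,$$
and extend $\Pi$-equivariantly to $x\in\tY$. The map $x\mapsto\mu_x$ is locally Lipschitz in total variation.

If $z\in H_\Om$ is not a value of $\pi_\Om$, let $u_z(y)\in T_zH_\Om$ be the unit vector pointing toward $\pi_\Om(y)$, and define
$$S(x,z)=\int u_z(y)\,d\mu_x(y).$$
Call such a point $z$ a {\bf median} of $x$ if $S(x,z)=0$ and the vectors $u_z(y)$ do not almost surely lie on one line.

\begin{lem}\label{L:unique}
Each $x\in\tY$ has at most one median $F(x)$ in $\bigsqcup_\Om H_\Om$. The domain $\cD$ of $F$ is open, and $F$ is locally Lipschitz and $\Pi$-equivariant.
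\end{lem}

\begin{proof}
Suppose $z\in H_\Om$ is a median. No value of $\pi_\Om$ has $\mu_x$-mass $1/2$ or more, since otherwise $S(x,z)=0$ would force all $u_z(y)$ onto one line. By $(*)$, this can happen for at most one $\Om$.

The vector field $-S(x,\cdot)$ is the gradient of a finite convex combination of distance functions and Busemann functions. Its Hessian at $z$ is
\begin{equation}\label{E:hessian}
A=\int\coth d(z,\pi_\Om y)\,(I-u_z\otimes u_z)\,d\mu_x\ \ge\ I-h,\qquad h=\int u_z\otimes u_z\,d\mu_x .
\end{equation}
The form $h$ has trace $1$ and rank at least $2$, so $A$ is positive definite. Hence $z$ is the unique minimum of a convex function. The remaining statements follow from the implicit function theorem and the equivariance of the construction.
\end{proof}

\begin{lem}\label{L:onto}
For each hyperbolic region $\Om$, almost every $z\in H_\Om$ is the median of some $x\in\tY$.
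\end{lem}

\begin{proof}
Assume that $z$ is not in the convex hull of any three values of $\pi_\Om$. This excludes a null set. It is then enough to find a zero of $S(\cdot,z)$, because the condition on lines holds automatically at a zero.

Choose a triangulation of $Y$ that contains $\Sigma$ as a subcomplex. Let $\mu^1_x$ be the barycentric coordinates of its lift, regarded as a measure on the vertices. Define $S^s:\tY\to T_zH_\Om$ like $S(\cdot,z)$, using the measures $(1-s)\mu_x+s\mu_x^1$ for $s\in[0,1]$. If $x\in\partial\tY$, these measures are supported in one boundary plane, so $S^s(x)$ is a unit vector.

We claim that the zeros of all the $S^s$ lie in one compact set. Choose compact connected sets $B\subset B^+\subset\tY$ such that $\Pi_0B=\tY$ and $B^+$ supports $\mu_x$ and $\mu^1_x$ for all $x\in B$. Suppose some $S^s$ has a zero in $\gamma B$, where $\gamma\in\Pi_0$. Then $z$ lies in the convex hull of the finite set $\pi_\Om(\gamma B^+)$. In particular $\pi_\Om$ is not constant on $\gamma B^+$, so $\gamma B^+$ meets $\overline\Om$. The stabilizer of $\Om$ in $\Pi_0$ acts cocompactly on $\overline\Om$, so these $\gamma$ lie in finitely many of its cosets. Finally, the translates under a lattice of the convex hull of finitely many interior points and parabolic points form a locally finite family. So only finitely many $\gamma$ occur, and the claim follows.

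Thus $S^0$ and $S^1$ have the same degree at $0$. The map $S^1$ is affine on each tetrahedron. It vanishes there exactly when $z$ lies in the geodesic tetrahedron spanned by the $\pi_\Om$-images of the vertices, and its local degree is the orientation sign of that tetrahedron, up to one overall sign.

Tetrahedra outside $\overline\Om$ are collapsed to points. The others define an equivariant straight map from $\overline\Om$ to $\overline{H_\Om}$, which collapses the boundary spheres to points and the boundary planes to their parabolic points. This map is equivariantly homotopic, along geodesics, to a collapsing map given by the hyperbolic structure of the piece. So the signed number of tetrahedra containing $z$ is $\pm1$. Hence $S^0=S(\cdot,z)$ has a zero.
\end{proof}

The map $F$ descends to a map from an open subset of $W=\Pi\backslash\tY$ onto almost all of $N$. Let $\Jac F$ be the absolute value of its Jacobian, extended by zero. The area formula gives, for every Borel set $E\subset W$,
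\begin{equation}\label{E:area}
\vol\big(N\setminus F(E)\big)\le\int_{W\setminus E}\Jac F .
\end{equation}

\subsection{The Jacobian}

Let $\psi(y)\in T_x^*\tW$ be the logarithmic derivative, with respect to $x$, of the density of $\mu_x$ at $y$. Define
$$\cI=\int\psi\otimes\psi\,d\mu_x,\qquad J=\int u_z\otimes\psi\,d\mu_x,\qquad z=F(x).$$
Differentiating $S(x,F(x))=0$ gives $A\circ dF=J$. By the Cauchy--Schwarz inequality for Gram determinants, $|\det J|\le(\det h\det\cI)^{1/2}$. With (\ref{E:hessian}) this yields, almost everywhere on $\cD$,
\begin{equation}\label{E:jac}
\Jac F=\frac{|\det J|}{\det A}\le\frac{(\det h)^{1/2}}{\det(I-h)}\,(\det\cI)^{1/2}\le\frac{3\sqrt3}{8}\,(\det\cI)^{1/2}.
\end{equation}

The last step is the inequality of \cite{BCG}. We recall its proof, since we need the case of near equality. Let $a,b,c$ be the eigenvalues of $h$, so that $a+b+c=1$. Put $e_2=ab+bc+ca$ and $e_3=abc$. Then $\det(I-h)=e_2-e_3$, and the inequality follows from $e_3\le e_2/9$ and $e_2^2\ge3e_3$. Near equality forces $1/a+1/b+1/c=e_2/e_3$ to be near $9$, and so $h$ is near $I/3$.

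\begin{lem}\label{L:jac}
We have $\Jac F\le1+o(1)$ at deep points. The integral of $\Jac F$ over the rest of $W$ is $O(n)$.
\end{lem}

\begin{proof}
Let $w(y)$ be the unit vector at $x$ pointing toward $y$, and let $t$ be the distance from $x$ to $y$ in the exponential chart. For the family $\nu_x$,
$$\psi=\Big(2-\frac{2\eta'(t/L)}{L\,\eta(t/L)}\Big)w .$$
The sphere of radius $t$ has area $4\pi\sinh^2t$, so the density of $t/L$ converges to a multiple of $\eta^2$. Therefore
\begin{equation}\label{E:fisher}
\int|\psi-2w|^2\,d\nu_x=o(1),\qquad\cI_\nu=\big(\tfrac43+o(1)\big)I .
\end{equation}
Since $(4/3)^{3/2}=8/(3\sqrt3)$, the first claim follows from (\ref{E:jac}).

The measures $\lambda_x$ and $\nu_x$ are mutually singular, so in general
$$\cI=\cos^2\alpha\;\cI_\lambda+\sin^2\alpha\;\cI_\nu+4\,d\alpha\otimes d\alpha,\qquad\cI_\lambda=\sum_i\frac{d\lambda_i\otimes d\lambda_i}{\lambda_i}.$$
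A geodesic tetrahedron of diameter at most $10$ is a uniformly Lipschitz function of its barycentric coordinates. So the hyperbolic metric is $O(1)\,\cI_\lambda$, and hence $\cI\le O(1)\,\cI_\lambda$. With the metric $\cI_\lambda$, each tetrahedron is an orthant of the $3$-sphere of radius $2$. By (\ref{E:jac}), the integral of $\Jac F$ over one tetrahedron is $O(1)$. The points that are not deep lie in $O(n)$ tetrahedra of $T$.
\end{proof}

Apply (\ref{E:area}) with $E=\emptyset$. Together with (\ref{E:lower}) and Lemma \ref{L:jac}, it gives
\begin{equation}\label{E:volumes}
V-O(n)\le\vol(N)\le\int_W\Jac F\le(1+o(1))V .
\end{equation}
So we can choose $\tau=o(1)$ such that the set $\cG$ of deep points with $\Jac F\ge1-\tau$ satisfies
\begin{equation}\label{E:good}
\vol(W\setminus\cG)=o(V).
\end{equation}
We also write $\cG$ for its preimage in $\tW$.

\subsection{Local isometries}

For $x\in\cG$, let $\Om(x)$ be the region with $F(x)\in H_{\Om(x)}$. Let $Q_x$ be the orthogonal part of $J$. Let $I_x:\H^3\to H_{\Om(x)}$ be the isometry which sends $\dev(x)$ to $F(x)$ with derivative $Q_x$. These objects depend on $x$ measurably and $\pi_1(W)$-equivariantly.

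\begin{lem}\label{L:shadow}
Let $x\in\cG$, and give $\overline{H_{\Om(x)}}$ the Euclidean metric of the ball model centered at $F(x)$. Outside a set of $\nu_x$-measure $o(1)$, the points $\pi_{\Om(x)}(y)$ and $I_x(\dev y)$ are at distance $o(1)$.
\end{lem}

\begin{proof}
At $x$, both inequalities in (\ref{E:jac}) are equalities up to a factor $1+o(1)$. This has three consequences. First, $h=I/3+o(1)$.

Second, $\det A=(1+o(1))\det(I-h)$. Since $A\ge I-h$, it follows that
$$2\int\big(\coth d(F(x),\pi_{\Om(x)}y)-1\big)\,d\nu_x=\tr\big(A-(I-h)\big)=o(1).$$
So $\pi_{\Om(x)}(y)$ is near the sphere at infinity for most $y$.

Third, $|\det J|=(2/3)^3+o(1)$, while $\|J\|\le(\|h\|\,\|\cI\|)^{1/2}=2/3+o(1)$. Hence $J=\frac23Q_x+o(1)$. By (\ref{E:fisher}),
$$\int\langle u_{F(x)},Q_xw\rangle\,d\nu_x=\tfrac12\tr(Q_x^*J)+o(1)=1+o(1).$$
So for most $y$ the direction from $F(x)$ to $\pi_{\Om(x)}(y)$ is close to $Q_xw(y)$. The point $I_x(\dev y)$ lies in the direction $Q_xw(y)$ at distance at least $L$.
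\end{proof}

\begin{lem}\label{L:overlap}
Fix $s>0$. If $x,x'\in\cG$ are at distance at most $s$, then far enough along the sequence $\Om(x)=\Om(x')$. Moreover, $I_x^{-1}I_{x'}$ moves every point of $B(\dev x,s)$ by $o(1)$.
\end{lem}

\begin{proof}
Use the exponential chart at $x$, with $\dev(x)=o$. Let $\nu$ be $\nu_x$ conditioned on the shell $5L/4\le t\le7L/4$. Then $\nu$ is bounded by a constant multiple of each of $\nu_x$ and $\nu_{x'}$, the constant depending only on $s$. So Lemma \ref{L:shadow} holds for both $x$ and $x'$ outside a set of $\nu$-measure $o(1)$.

The ball models centered at $x$ and $x'$ are uniformly equivalent. Thus both $I_x^{-1}\pi_{\Om(x)}(y)$ and $I_{x'}^{-1}\pi_{\Om(x')}(y)$ are $o(1)$-close to $y$ in the closed unit ball, for $\nu$-most $y$. Also $\nu$ converges to the uniform measure on the sphere at infinity. In particular, neither $\pi_{\Om(x)}$ nor $\pi_{\Om(x')}$ is constant on a set of $\nu$-measure $1/2$. By $(*)$, $\Om(x)=\Om(x')$.

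Put $g=I_{x'}^{-1}I_x$. It sends a point close to $y$ to a point close to $y$, for $\nu$-most $y$. If $g$ tended to infinity along a subsequence, it would send the complement of a small neighborhood of one boundary point into a small neighborhood of another, which is impossible. So $g$ is bounded. Every limit of $g$ fixes almost every point of the sphere at infinity, and is therefore the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We average the isometries $I_y$. Let $\theta$ be a smooth radial probability density supported in the unit ball of $\H^3$. For $x\in\tW$ put
$$m(x)=\int_{\cG}\theta(x,y)\,dy,$$
where $\theta(x,y)$ is evaluated in the exponential chart at $y$. Let $W_1=\{m>1/2\}$ and $W_2=\{m>3/4\}$, regarded as open subsets of $W$. We have $m\le1$ and $\int_Wm=\vol(\cG)$. So (\ref{E:good}) gives $\vol(W\setminus W_2)=o(V)$.

Let $x\in\tW$ lie over $W_1$. By Lemma \ref{L:overlap}, all $y\in\cG$ within distance $1$ of $x$ have the same region $\Om$. View $H_\Om$ as a hyperboloid in Minkowski space, and let $\widetilde\phi(x)\in H_\Om$ be the positive multiple of
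$$\int_{\cG}\theta(x,y)\,I_y(\dev x)\,dy$$
that lies on it. The map $\widetilde\phi$ is smooth and equivariant, so it descends to $\phi:W_1\to N$.

Fix $s$, and let $y\in\cG$. The isometries $I_{y'}$ with $y'\in\cG\cap B(y,s+1)$ are $o(1)$-close to $I_y$, and $m>1/2$ over $W_1$. Hence
\begin{equation}\label{E:C2}
\widetilde\phi\text{ is $o(1)$-close to }I_y\circ\dev\text{ in the $C^2$ norm on the part of $B(y,s)$ over $W_1$.}
\end{equation}
Every point over $W_1$ is within distance $1$ of $\cG$. So (\ref{E:C2}), with $s=r+2$, gives (2) and (3) on all of $W_1$. It remains to make $\phi$ injective and to prove (1).

Let $x\in\cG$ lie over $W_2$. The function $m$ is uniformly Lipschitz, so a ball of fixed radius about $x$ lies over $W_1$. By (\ref{E:C2}), the image of this ball under $\widetilde\phi$ contains $I_x(\dev x)=F(x)$. Thus $F(\cG\cap W_2)\subset\phi(W_1)$. By (\ref{E:area}) and Lemma \ref{L:jac},
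$$\vol\big(N\setminus\phi(W_1)\big)\le O(n)+(1+o(1))\vol\big(W\setminus(\cG\cap W_2)\big)=o(V).$$
With (\ref{E:volumes}), this shows $\vol(\phi(W_1))\ge V-o(V)$. On the other hand,
$$\int_N\#\phi^{-1}(z)\,dz=\int_{W_1}\Jac\phi\le V+o(V).$$
So the points of $W_1$ that share their image with another point have volume $o(V)$. The preimage of the singular set of $N$ is null.

Choose a compact set of volume $V-o(V)$ in $W_1$ that avoids both of these sets. The map $\phi$ is injective on it, and is a local diffeomorphism at each of its points. So $\phi$ is a diffeomorphism on some open neighborhood $W'$ of it. Put $N'=\phi(W')$. Then $W'$, $N'$ and $N$ all have volume $V+o(V)$, which proves (1).
\end{proof}

\subsection{Consequences}

\begin{thm}\label{T:almost}
The group $\Isom(\H^3)$ is almost flexibly stable.
\end{thm}

\begin{proof}
Given $\delta$, $C$ and $\cO$, choose $r$ with $C\subset U_r$. Let $M$ be a $(U_{2R},\eps)$-sofic approximation with $R$ large and $\eps$ small. Lemmas \ref{L:frames} and \ref{L:triangulate} give a manifold $W$ to which Theorem \ref{T:main} applies, with a parameter much smaller than $\delta$.

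The frame bundle $X$ of $N$ is a finite union of quotients of $G$ by lattices. Let $M'$ be the set of frames in $M_1$ that lie over $W'$, and let $X'=\Phi(M')$. The map $\Phi$ is a $K$-equivariant homeomorphism covering $\phi$, so its Jacobian is that of $\phi$. Conditions (1) and $(2')$ follow.
\end{proof}

If $M$ is a local $\PSL(2,\C)$-space, let $\overline M$ be its {\bf mirror image}, obtained by twisting the action by complex conjugation.

\begin{cor}\label{C:mirror}
For $\PSL(2,\C)$, conditions $(1)$ and $(2')$ of Definition \ref{D:stable} can be met for $M\sqcup\overline M$, for every sufficiently good sofic approximation $M$.
\end{cor}

\begin{proof}
Lemma \ref{L:frames} gives an oriented manifold $Z$. The bundle of all frames of $Z$ is $M_0\sqcup\overline{M_0}$. Proceed as in the proof of Theorem \ref{T:almost}. As a $\PSL(2,\C)$-space, $X$ is again a finite union of quotients by lattices.
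\end{proof}

Theorem \ref{T:main} makes no assumption on the injectivity radius, so it also applies to limits other than $\H^3$. For a frame $p$ over a deep point of $W$, call $\{g\in U_R:p.g=p\}$ its stabilizer. A sequence of manifolds or orbifolds {\bf converges} to an invariant random subgroup $\mu$ of $G$ if the stabilizer of a uniformly random frame converges in law to $\mu$ in the Chabauty topology. This is Benjamini--Schramm convergence.

\begin{cor}\label{C:BS}
Let $W_i$ satisfy the hypotheses of Theorem \ref{T:main} with $R_i\to\infty$ and $\eps_i\to0$. If $W_i$ converges to $\mu$, then so do the complete orbifolds $N_i$. In particular, the lattice quotients in Theorem \ref{T:almost} are themselves sofic approximations.
\end{cor}

\begin{proof}
Fix $r$. Right translations preserve volume. By Markov's inequality, all but a proportion $o(1)$ of the frames $p$ over $W'$ have the following property: $p.g$ lies over $\cG\cap W'$ for all $g\in U_{r+2}$ outside a set of measure $o(1)$.

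For such $p$, all of $p.U_r$ lies over $W_1$, where $\Phi$ is defined. By (\ref{E:C2}), we have $\Phi(p.g)=\Phi(p)\beta(g)$ for a map $\beta:U_r\to G$ that fixes $1_G$ and is $o(1)$-close to the inclusion in the $C^1$ norm. If $g\in U_r$ fixes $p$, then $\beta(g)$ fixes $\Phi(p)$.

Conversely, suppose $\gamma\in U_{r-2}$ fixes $\Phi(p)$. The map $k\mapsto k'=\beta^{-1}(\gamma\beta(k))$ almost preserves measure on $U_1$. So there is $k\in U_1$ for which $p.k$ and $p.k'$ both lie over $W'$. These frames have the same image under $\Phi$, so they are equal. Hence $k'k^{-1}$ fixes $p$, and it is $o(1)$-close to $\gamma$.

Thus the stabilizers of $p$ and $\Phi(p)$ are close in the Chabauty topology. Finally, $\Phi$ carries normalized volume to normalized volume up to an error $o(1)$ in total variation.
\end{proof}

\begin{remark}
By \cite[Theorem 3.9]{BB}, a sofic approximation to a lattice in $G$ induces one to $G$. So Theorem \ref{T:almost} also attaches hyperbolic orbifolds to every sofic approximation of a hyperbolic $3$-manifold group. Corollary \ref{C:BS} shows that the invariant random subgroups of $\Isom(\H^3)$ that are not limits of lattices, in the spirit of \cite{Gel}, cannot be approximated by incomplete manifolds with negligible boundary either.
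\end{remark}

\section{Open problems}

\subsection{Orientation}

\begin{problem}
Is $\PSL(2,\C)$ almost flexibly stable? Our method would require closing up $W$ by an oriented manifold with $o(V)$ tetrahedra, instead of by mirrors. This is related to Gromov's question on null-cobordisms of linear size, in the case of surfaces.
\end{problem}

\subsection{Weaker hypotheses}

\begin{problem}
Does Theorem \ref{T:main} hold when the curvature of $W$ is only close to $-1$? Exact holonomy enters essentially only through Lemma \ref{L:lower}.
\end{problem}

\begin{problem}
What is the best dependence of $R$ and $\eps$ on $\delta$ in Theorem \ref{T:main}?
\end{problem}

\subsection{Higher dimensions}

\begin{problem}
Is $\Isom(\H^m)$ almost flexibly stable for some $m\ge4$? Covers branched over a totally geodesic submanifold of codimension two and small relative volume are natural candidates for a counterexample.
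\end{problem}

\end{document}
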